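\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{On Hooley's parity condition in the asymptotic sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a non-negative sequence $(a_n)$ has level of distribution $x^{1-\eta}$, and that $\mu(n)a_n$ cancels on the multiples of $d$, on average over $d\le x^{\alpha}$. We show that as $\eta\to0$, the least $\alpha$ which forces the sequence to contain primes has exact order $\eta\log\log(1/\eta)/\log(1/\eta)$. We also answer two questions left open by Ford.
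\end{abstract}

\maketitle

\section{Introduction}

A basic task of sieve theory is to decide whether a sequence $(a_n)$ of non-negative numbers gives the primes their expected weight. The starting point is a formula
$$
\sum_{\substack{n\le x\\ d|n}}a_n=g(d)x+r_d(x)\qquad(d\text{ squarefree}),
$$
in which $g$ is multiplicative and the remainders obey
$$
R(\nu):\quad \forall B>0,\ \sum_{d\le x^\nu}\mu^2(d)|r_d(x)|\ll_B\frac{x}{\log^Bx}.
$$
Throughout we assume that
\be\label{standing}
0\le a_n\ll_\varepsilon n^\varepsilon,\qquad 0\le g(p)<1,\qquad g(p)=1/p+O(1/p^2).
\ee
With $\Lambda_k=\mu*\log^k$ and $H=\prod_p(1-g(p))(1-1/p)^{-1}$, the expected formula is
\be\label{Sk}
S_k(x):=\sum_{n\le x}a_n\Lambda_k(n)\sim kHx(\log x)^{k-1}.
\ee
The case $k=1$ counts primes, and for $a_n=\Lambda(n+2)$ it counts twin primes.

Selberg's sequence $a_n=1+\lambda(n)$, with $\lambda$ the Liouville function, satisfies $R(\nu)$ for every $\nu<1$ and vanishes on the primes \cite{Se}. Bombieri \cite{Bo} proved that the same hypotheses do give \eqref{Sk} for $k\ge2$, and that the balance between even and odd numbers of prime factors is essentially all they leave undetermined. Ford \cite{Fo} showed that \eqref{Sk} can fail for every $k$ once $\nu<1$ is fixed.

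One remedy is to assume a bilinear estimate, as Friedlander and Iwaniec did in \cite{FI}. Ford and Maynard \cite{FM} have developed a general theory of such hypotheses. They proved in particular that, for each $\nu<1$, a sufficiently narrow bilinear range cannot force primes. Another remedy, proposed by Hooley and recorded in \cite{Fo}, is to assume only that the sequence has no parity bias in progressions:
$$
M(\alpha):\quad \forall B>0,\ \sum_{d\le x^\alpha}\Bigl|\sum_{\substack{n\le x\\ d|n}}\mu(n)a_n\Bigr|\ll_B\frac{x}{\log^Bx}.
$$
Ford left two questions open. Can \eqref{Sk} fail for $k=1$ under $R(\nu)$ and $M(0)$? And what happens when $\alpha+\nu>1$? Both are cases of a more general problem, which is to find how much parity information is needed to produce primes at a given level of distribution.

The identity $\Lambda=\mu*\log$ suggests the answer $\alpha=1-\nu$, since $R(\nu)$ handles the divisors below $x^\nu$ and $M(\alpha)$ those above $x^{1-\alpha}$. Murty and Vatwani \cite{MV} derived the infinitude of twin primes in this way, from hypotheses with $\alpha+\nu=1$. We show that for $\nu$ near $1$ this answer has the wrong order of magnitude, and we find the right one. Put
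$$
\vartheta(\eta)=\eta\,\frac{\log\log(1/\eta)}{\log(1/\eta)}.
$$

\begin{theorem}\label{thm1}
There are positive $c,C,\eta_0$, depending only on $g$, such that if $0<\eta<\eta_0$, $0\le\alpha\le1/2$, and $(a_n)$ satisfies $R(1-\eta)$ and $M(\alpha)$, then
$$
\limsup_{x\to\infty}\Bigl|\frac{S_1(x)}{x}-H\Bigr|\ll_g e^{-c\alpha/\vartheta(\eta)}+\frac{\log\log(1/\eta)}{\log(1/\eta)}.
$$
In particular, if $\alpha\ge C\vartheta(\eta)$ then $S_1(x)\ge Hx/2$ for all large $x$.
\end{theorem}

\begin{theorem}\label{thm2}
There is an absolute $c>0$ such that for every sufficiently small $\eta>0$, some sequence with $0\le a_n\le2$ and $g(d)=1/d$ satisfies $R(1-\eta)$ and $M(c\vartheta(\eta))$, and has $a_p=0$ for every prime $p$.
\end{theorem}

Theorem \ref{thm2} answers Ford's first question in a strong form. The second is much easier, and yields to the splitting of divisors used in \cite{MV}.

\begin{theorem}\label{thm3}
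If $0<\alpha,\nu<1$ and $\alpha+\nu>1$, then $R(\nu)$ and $M(\alpha)$ imply \eqref{Sk} for every $k\ge1$.
\end{theorem}

By Theorem \ref{thm1}, there are $\gg x/\log^2x$ twin primes up to $x$ if, for one small $\eta$, the primes have level of distribution $1-\eta$ and $\mu(p-2)$ has level $C\vartheta(\eta)$. Both hypotheses remain unproved. Building on \cite{OA}, L\"u, Wang and Wu \cite{LWW} and Lichtman \cite{Li} have recently obtained cancellation in $\mu$ on shifted primes, but the savings are too small even for $M(0)$.

The reason behind Theorem \ref{thm1} is a rigidity property of the parity bias on the multiples of an integer $k$. One might expect this bias to depend freely on the prime factors of $k$ below $x^\eta$. However, $R(1-\eta)$ transmits a faint trace of any such dependence to larger primes. That trace accumulates on integers with many prime factors, until it contradicts $a_n\ge0$. The effect persists down to primes of size about $x^{\vartheta(\eta)}$.

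Our constants $c$ and $C$ are far apart. We do not know whether the threshold is asymptotic to a multiple of $\vartheta(\eta)$, nor what it is when $\nu$ is far from $1$. The case $\nu=1/2$ would be of particular interest.

\section{Overall plan}

Implied constants may depend on $g$, but not on $\eta$ unless we say so. The symbol $o(\cdot)$ refers to $x\to\infty$ with all other parameters fixed. An integer is \emph{$y$-rough} if its prime factors all exceed $y$. For fixed $\sigma>0$, an $x^\sigma$-rough integer up to $x$ has boundedly many divisors. By \eqref{standing}, those which are not squarefree contribute $O(x^{1-\sigma/2})$ to our sums, and we discard them without comment.

From sieve theory we need the fundamental lemma \cite[Chapter 19]{Ko}.

\begin{lemma}\label{FL}
Let $\kappa\ge2$ and let $\mathcal P$ be a set of primes up to $y$. There are weights $|\theta_e^\pm|\le1$, supported on squarefree $e\le y^\kappa$ composed of primes of $\mathcal P$, such that the functions $\theta^\pm(n)=\sum_{e|n}\theta_e^\pm$ bound from above and below the indicator of the integers with no prime factor in $\mathcal P$, and
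$$
\sum_e\theta^\pm_eg(e)=\bigl(1+O(\kappa^{-\kappa/2})\bigr)\prod_{p\in\mathcal P}(1-g(p)).
$$
The same holds with $g(e)$ replaced by $1/e$.
\end{lemma}

Put $b_n=a_n-H$. By the Prime Number Theorem, constant sequences satisfy $M(\alpha)$ for every $\alpha<1$. So $M(\alpha)$ passes from $(a_n)$ to $(b_n)$.

\begin{lemma}\label{sieve}
Assume $R(\nu)$, fix $\sigma>0$ and let $y\ge x^\sigma$. Let $d$ be squarefree and $x^\sigma$-rough, with $\kappa:=\log(x^\nu/d)/\log y\ge3$. For every interval $J\subseteq(0,x]$,
$$
\sum_{\substack{dm\in J\\ m\ y\text{-rough}}}b_{dm}\ll\frac{xe^{-\kappa}}{d\log y}+\epsilon_d,\qquad
\sum_{\substack{dm\le x\\ m\ y\text{-rough}}}|b_{dm}|\ll\frac{x}{d\log y}+\epsilon_d,
$$
where the $\epsilon_d$ do not depend on $J$ and $\sum_d\epsilon_d=o(x/\log x)$.
\end{lemma}

\begin{proof}
Apply $R(\nu)$ at the multiples of $x/\log^3x$, and use $a_n\ge0$ between them. This shows that $\max_{x'\le x}|r_q(x')|$, summed over squarefree $q\le x^\nu/\log^3x$, is $O(x/\log^2x)$. Now apply Lemma \ref{FL} with parameter $\kappa-1$ to $(a_{dm})$ and to the constant $H$, sifting by the primes $p\le y$ with $p\nmid d$. The two main terms agree up to a factor $1+o(1)$, and each remainder occurs boundedly often.
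\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Here constants may depend on $k,\alpha,\nu$. Choose $\beta,\delta>0$ with $1-\nu+\delta<\beta<\alpha-\delta$, and let $\sigma>0$ be small. It is enough to bound $\sum_{n\le x}b_n\Lambda_k(n)$ by $x(\log x)^{k-1}$ times a quantity tending to $0$ with $\sigma$.

The function $\Lambda_k$ is supported on integers with at most $k$ distinct prime factors, and $\Lambda_k(n)\ll(\log x)^k\prod_{p|n}(\log p/\log x)$ for $n\le x$. Sort $n$ by the product $d$ of its distinct prime factors up to $x^{\nu/(k+2)}$. By Lemma \ref{FL}, each class has $\sum|b_n|\ll x/(d\log x)$, apart from remainders covered by $R(\nu)$. So the $n$ with a prime factor up to $x^\sigma$ contribute $O(\sigma x(\log x)^{k-1})$.

For $x^\sigma$-rough $n$, write $\Lambda_k(n)=\sum_{dm=n}\mu(d)\log^km$. By Lemma \ref{sieve} and partial summation, the terms with $m>x^\beta$ contribute $O(\sigma^{-2}e^{-\delta/\sigma}x(\log x)^{k-1})$. In the others write $\mu(d)=\mu(n)\mu(m)$. Keep the condition that $m$ is rough, and replace the condition that $n$ is rough by a weight $\theta^+(n)$ of level $x^\delta$. The resulting sum is negligible by $M(\alpha)$. Since $n$ has at most $2^{1/\sigma}$ rough divisors, the replacement costs at most
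$$
2^{1/\sigma}(\log x)^k\sum_{n\le x}(\theta^+-\theta^-)(n)(a_n+H)\ll\frac{2^{1/\sigma}}{\sigma}\Bigl(\frac\sigma\delta\Bigr)^{\delta/2\sigma}x(\log x)^{k-1}.\qedhere
$$
\end{proof}

For Theorem \ref{thm1}, take $\nu=1-\eta$ and set
\be\label{params}
\begin{gathered}
T=10^7,\qquad N=\frac1{10\eta},\qquad u=10^{-10}\frac{\log N}{\log\log N},\\
Y=x^{2\eta},\qquad z=Y^{1/u},\qquad z_0=Y^{\eta/2}.
\end{gathered}
\ee
Call $t_p=\log p/\log Y$ the \emph{size} of $p$. For squarefree $z_0$-rough $k\le x^{1/2}$, we measure the parity bias on the multiples of $k$ by
$$
\gamma_x(k)=\frac{k\log z}{x}\sum_{\substack{m\le x/k\\ m\ z\text{-rough}}}\lambda(km)b_{km}.
$$
A \emph{pattern} is a finite multiset $\pi=\{t_1,\dots,t_j\}$ in $(0,T]$, and $|\pi|$ denotes the sum of its parts. For each $j$, place the mass $\gamma_x(p_1\cdots p_j)\prod t_{p_i}/p_i$ at the point $(t_{p_1},\dots,t_{p_j})$. By Lemma \ref{sieve} and Mertens' theorem, any sequence $x\to\infty$ has a subsequence along which these measures converge weakly, and their limits have densities $\gamma(\pi)\ll1$. Integrals of bounded piecewise continuous functions then converge as well. We fix such a subsequence, and set $\gamma(\pi)=0$ if $|\pi|>1/(4\eta)$ or if $\pi$ has a part below $\eta/2$.

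We next set up notation for the linear relations that $\gamma$ satisfies. For a complex measure $X$ on patterns put
$$
\|X\|=\int d|X|,\qquad\|X\|'=\int e^{|\pi|}\,d|X|.
$$
Let $\BB$ consist of the $X$ with $\|X\|'<\infty$ which are absolutely continuous on the patterns with $j$ parts, for each $j$. Union of patterns defines a convolution, which makes $\BB$ a commutative Banach algebra. Both norms are submultiplicative. We write $\gamma(X)=\int\gamma\,dX$.

For $f\in L^1(0,T]$, let $S(f)$ be the measure $f(t)\,dt$ on patterns with one part, and let $\Delta(f)=\int f-S(f)$. Thus
\be\label{Delta}
\gamma(X\Delta(f))=\iint f(t)\bigl(\gamma(\pi)-\gamma(\pi\cup\{t\})\bigr)\,dt\,dX(\pi).
\ee
We shall often use
\be\label{norms}
\|e^{-\Delta(f)}\|=\exp\int(|f|-\re f),\qquad\|e^{\Delta(f)}\|'\le\exp(2e^T\|f\|_1).
\ee

Call a function $\Phi$ with values in $\BB$ or $\mathbb C$ \emph{tame} if it is holomorphic and polynomially bounded on $\re s\ge0$. It is then the Laplace transform of a distribution supported on $[0,\infty)$, and products correspond to convolutions. The value of this distribution at a test function $\psi$ is
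$$
\la\Phi,\psi\ra=\frac1{2\pi}\int\hat\psi(i\tau)\Phi(i\tau)\,d\tau,\qquad\hat\psi(s)=\int\psi(t)e^{st}\,dt.
$$
Our main examples are the normalized Euler products
$$
R_V(s)=\exp\Delta(e_s\one_{(0,V]}),\qquad e_s(t)=\frac{e^{-st}-1}{t}.
$$
For $\re s\ge0$ we have $|e_s(t)|\le\min(|s|,2/t)$, so $\|e_s\|_1\ll\log(2+|s|)$. Hence $R_V$ and $1/R_V$ are tame.

A linear functional $\gamma$ on $\BB$ is \emph{$N$-admissible} if $|\gamma(X)|\le\|X\|$ and
\be\label{adm}
|\gamma(X\la R_V,\psi\ra)|\le e^{-N}\|X\|'\|\psi\|_\infty
\ee
for all $X\in\BB$, all $1<V\le T$ and all test functions $\psi$ supported in $[1,V]$.

\begin{lemma}\label{lem:adm}
If $\eta$ is small and $C_0\ll1$ is a suitable constant, then the limiting bias divided by $C_0$ is $N$-admissible.
\end{lemma}

\begin{proof}
Let $\ell(v)=\one_{[\eta/2,V]}(v)/v$. For $1\le t\le V$, let $E_t$ be the restriction of $e^{-S(\ell)}$ to $|\pi|\le t$. We may ignore patterns with a part below $\eta/2$, and then
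$$
R_V(s)=\exp\Bigl(\int_0^Ve_s\Bigr)\,e^{S(\ell)}\,e^{-S(\ell(v)e^{-sv})}.
$$
The first factor is the Laplace transform of a rescaled Dickman density, which is constant on $[0,V]$. So $\la R_V,\psi\ra$ is a bounded multiple of $e^{S(\ell)}\int\psi(t)E_t\,dt$. Both $e^{S(\ell)}$ and $E_t$ have norm $\|\cdot\|'\ll1/\eta$. The part of $X$ with $|\pi|>1/(8\eta)$ has total variation at most $e^{-1/(8\eta)}\|X\|'$. It therefore suffices to prove
\be\label{XE}
\gamma(XE_t)\ll\eta^{-2}e^{-1/\eta}\|X\|
\ee
when $X$ has continuous densities and is supported on $|\pi|\le1/(8\eta)$.

The left side of \eqref{XE} is the limit of an average, over $z_0$-rough $q\le x^{1/4}$, of
$$
\sum_{\substack{k\le Y^t\\ k\ z_0\text{-rough}}}\frac{\mu(k)}k\gamma_x(qk)
=\lambda(q)\frac{q\log z}x\sum_{\substack{k\le Y^t\\ k\ z_0\text{-rough}}}\ \sum_{\substack{m\le x/qk\\ m\ z\text{-rough}}}\lambda(m)b_{qkm}.
$$
The terms $\epsilon_d$ of Lemma \ref{sieve} contribute $o(1)$ to this average. If $k>Y^t$ then $qm<x^{1-2\eta}$, and that lemma applies to the sum over $k$ with $y=z_0$ and $\kappa\ge1/\eta$. So we may drop the condition $k\le Y^t$ at a cost $O(\eta^{-2}e^{-1/\eta})$.

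For squarefree $n=km$, the sum of $\lambda(m)$ over the $z$-rough divisors $m$ of $n$ is $1$ if $n$ has no prime factor above $z$, and $0$ otherwise. The terms $n\le x^{1/2}$ are negligible. Each remaining $n$ has a divisor $d\le x^{1/4}$ with exactly $r=\lceil1/(8\eta)\rceil$ prime factors, all in $(z_0,z]$. For these divisors, $\sum1/d\le(\log(1/\eta))^r/r!\le e^{-1/\eta}$. The second estimate of Lemma \ref{sieve}, with modulus $qd$ and $y=z_0$, now gives \eqref{XE}.
\end{proof}

The rigidity described in the introduction is the following statement, which involves no arithmetic.

\begin{theorem}\label{thm4}
Let $N$ be large, let $u$ be given by \eqref{params}, and let $\gamma$ be $N$-admissible. If $|f|\le1$ and $f$ is supported on $[1/u,1]$, then $\gamma(\Delta(f))\ll u^{-4}$.
\end{theorem}

Write $\gamma^X$ for the functional $Z\mapsto\gamma(XZ)$. If $\gamma$ is $N$-admissible, then directly from the definition,
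\be\label{shift}
\begin{gathered}
\gamma^X\text{ is $N$-admissible if }\|X\|'\le1;\\
\gamma^X\text{ is $\tfrac N2$-admissible if }\|X\|\le1\text{ and }\|X\|'\le e^{N/2}.
\end{gathered}
\ee

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm4} to $\gamma^X/C_0$, using \eqref{Delta} and a countable dense family of $f$. We find that
\be\label{influence}
\int_{1/u}^1|\gamma(\pi\cup\{t\})-\gamma(\pi)|\,dt\ll u^{-4}
\ee
for $\pi=\emptyset$ and for almost every $\pi$ with $|\pi|\le1$.

By the Prime Number Theorem,
$$
S_1(x)-Hx=\sum_{\substack{km\le x\\ k,m\ z\text{-rough}}}\mu(m)(\log k)b_{km}+o(x).
$$
For the terms $k>Y$, use Lemma \ref{sieve} and partial summation in $k$. Group together the $m$ with $z^j\le x/m<z^{j+1}$, where $j\ge u-1$. In each group $\sum1/m\ll1$ and $\kappa\ge j/2$. These terms thus contribute $\ll x\sum_{j\ge u-1}je^{-j/2}\ll x/u$.

In the terms $k\le Y$, write $\mu(m)=\mu(k)\lambda(km)$. Their sum, divided by $x$, is
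$$
\sum_{\substack{k\le Y\\ k\ z\text{-rough}}}\frac{\mu(k)\log k}{k\log z}\gamma_x(k)\longrightarrow u\int|\pi|\gamma(\pi)\,dE(\pi),
$$
where $E$ is the restriction of $\exp(-S(\one_{[1/u,1]}(t)/t))$ to $|\pi|\le1$. Remove the parts of $\pi$ one at a time and use \eqref{influence}. This shows that replacing $\gamma(\pi)$ by $\gamma(\emptyset)$ costs
$$
\ll u\sum_{j\ge1}\frac j{j!}\,u^{-3}(\log u)^{j-1}=\frac1u.
$$
For $v\le u$, the $E$-measure of $\{|\pi|\le v/u\}$ is Dickman's function $\rho(v)$. So $u\int|\pi|\,dE=\int_0^uv\,d\rho(v)\ll1$.

Finally, let $\kappa=\alpha\log x/\log z=\alpha u/(2\eta)$. If $\kappa\ge2$, replace the roughness condition in $\gamma_x(1)$ by a weight $\theta^+$ of level $x^\alpha$, as in the proof of Theorem \ref{thm3}. Then $M(\alpha)$ gives $\gamma(\emptyset)\ll e^{-\kappa}$, and this bound is trivial for $\kappa<2$. Since $u\asymp\eta/\vartheta(\eta)$, the theorem follows.
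\end{proof}

We prove Theorem \ref{thm4} in two stages. Section \ref{sec:var} shows that primes of size about $10^4$ change the bias by at most a negative power of $N$. Section \ref{sec:small} uses this precision to descend to size $1/u$. Section \ref{sec:constr}, which is independent of these, proves Theorem \ref{thm2}.

\section{The variational argument}\label{sec:var}

We begin with two inequalities. The first uses boundedness in the manner familiar from the theory of approximate degree \cite{NS}.

\begin{lemma}\label{markov}
If $k\ge2$, and $|F|\le1$ and $|F^{(k)}|\le k!\,\delta^k$ on $[0,1/\delta]$, then $|F'(0)|\le4k^2\delta$.
\end{lemma}

\begin{proof}
The Taylor polynomial of degree $k-1$ is at most $2$ in modulus on $[0,1/\delta]$. Apply Markov's inequality for its derivative.
\end{proof}

\begin{lemma}\label{smooth}
If $f_1\ge0$ and $v=\int|f|^2/f_1<\infty$, then $\|\Delta(f)^ke^{-\Delta(f_1)}\|\le2\,k!\,v^{k/2}$.
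\end{lemma}

\begin{proof}
We have $|f_1+\xi f|-\re(f_1+\xi f)\le|\xi f|^2/(2f_1)$. So \eqref{norms} gives $\|e^{-\Delta(f_1+\xi f)}\|\le2$ for $|\xi|\le v^{-1/2}$. Apply Cauchy's estimate.
\end{proof}

Put $K=10^4$ and $w=N^{1/5}$. Fix a smooth $f_0$ with $0\le f_0\le1$, equal to $1$ on $[K,4K]$ and supported in $[K/2,5K]$. Fix also a smooth $\chi_0$ which is $0$ on $(-\infty,-1]$ and $1$ on $[-1/2,\infty)$.

\begin{lemma}\label{growth}
If $N$ is large and $\gamma$ is $N$-admissible, then $|\gamma(e^{-\xi_0\Delta(f_0)})|\le e^{Tw+1}$ for all complex $\xi_0$ with $|\xi_0|\le w^3$.
\end{lemma}

\begin{proof}
Suppose that this fails, and put $f_*=\xi_0f_0$. We first extract from $\gamma$ a nearly multiplicative functional which is not too small on $\Delta(f_0)$. We then show that \eqref{adm} rules it out.

\emph{Step 1: a nearly multiplicative functional.} For $f\in L^1(0,T]$ and $0\le\xi\le1$, put
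\begin{gather*}
\Psi(f,\xi)=\log|\gamma(e^{-\Delta(f+\xi f_*)})|-h(f)-\xi,\\
h(f)=\int_0^T\bigl(\sqrt{|f|^2+w^2}-\re f\bigr).
\end{gather*}
By \eqref{norms}, $\Psi\le2Tw^3$ and $\Psi(f,0)\le0$. By assumption, $\Psi(0,1)>0$. As $\Psi$ is upper semicontinuous and bounded above on a complete metric space, Ekeland's principle \cite{Ek} provides a point $(f,\xi)$ such that
\begin{gather}
\Psi(f,\xi)\ge\Psi(0,1)+\|f\|_1/w,\notag\\
\Psi(f',\xi')\le\Psi(f,\xi)+(\|f'-f\|_1+|\xi'-\xi|)/w\quad\text{for all }(f',\xi').\label{ekeland}
\end{gather}
Thus $\xi>0$ and $\|f\|_1\le2Tw^4$. The element $X=e^{-\Delta(f+\xi f_*)}$ satisfies $|\gamma(X)|\ge1$ and $\|X\|'\le e^{N/2}$. Put $\gamma^*=\gamma^X/\gamma(X)$. Then $\gamma^*(1)=1$, and $\gamma^*$ satisfies \eqref{adm} with $N/2$ in place of $N$. Letting $\xi'$ increase to $\xi$ in \eqref{ekeland} gives $\re\gamma^*(\Delta(f_*))\le-1+1/w$, so
\be\label{lower}
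|\gamma^*(\Delta(f_0))|\ge\tfrac12w^{-3}.
\ee

Let $D=1-\bar f/\sqrt{|f|^2+w^2}$. Then $|1-D|\le1$, so $|D|^2\le2\re D\le4$. The function $\sqrt{|v|^2+w^2}$ on $\mathbb C$ has gradient of norm at most $1$ and Hessian at most $1/w$. Taking $f'=f-y$ in \eqref{ekeland}, and using $|y|\le(|y|^2+1)/2$, we obtain
\be\label{key}
|\gamma^*(e^{\Delta(y)})|\le2\exp\Bigl(\re\int Dy+\int\min\bigl(|y|^2/w,\,3|y|\bigr)\Bigr)
\ee
for every $y\in L^1$. Schwarz's lemma, applied to $\zeta\mapsto\gamma^*(e^{\zeta\Delta(y)})e^{-\zeta\int Dy}$ on the disc $|\zeta|\le\sqrt w/\|y\|_2$, now gives
\be\label{mult}
\gamma^*(e^{\Delta(y)})=e^{\int Dy}\bigl(1+O(\|y\|_2/\sqrt w)\bigr)\qquad(\|y\|_2\le\sqrt w).
\ee

\emph{Step 2: $D$ is small.} The scalar function $R(s)=\exp\int_0^TDe_s$ is tame. Let $r$ be its distribution. We have $\|e_{i\tau}\|_2^2\ll|\tau|$. Using \eqref{mult} where it applies and \eqref{key} elsewhere, we get
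$$
\gamma^*(R_T(i\tau))=R(i\tau)+O\bigl(w^{-1/2}(1+|\tau|)^{O(1)}\bigr).
$$
So \eqref{adm} implies, with an absolute $m$, that
\be\label{rsmall}
\la r,\psi\ra\ll w^{-1/2}\|\psi\|_{C^m}\qquad(\operatorname{supp}\psi\subseteq[1,T]).
\ee

We gain positivity by multiplying by the conjugate, as in the classical use of $\zeta(s)^2L(s,\chi)L(s,\bar\chi)$. The transform of $r*\bar r$ is $\exp\int2(\re D)e_s$. Hence $r*\bar r$ is the law of the sum $W$ of the points of a Poisson process on $(0,T]$ with intensity $2\re D(t)\,dt/t$.

Let $1\le\Theta\le T/10$. Take a smooth $\phi\ge0$ equal to $1$ on $[4\Theta,5\Theta]$ and supported in $[3\Theta,6\Theta]$. Take a smooth real $\omega$ vanishing on $(-\infty,-1]$, with $\omega(v)+\omega(-v)=1$. Then $\mathbb E\phi(W)=2\re\la r,\psi\ra$, where $\psi(t)$ is obtained by applying $\bar r$ in the variable $t'$ to
$$
\phi(t+t')\omega(t-t')\chi_0(t)\chi_0(t').
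$$
This $\psi$ is supported in $[1,T]$ and has bounded $C^m$ norm. By \eqref{rsmall},
$$
\mathbb P(4\Theta\le W\le5\Theta)\ll w^{-1/2}.
$$

Given $0<t\le T/100$, choose $\Theta=\max(1,10t)$ and $k=\lceil4\Theta/t\rceil\le5\Theta/t$. Let $\mathfrak m\le1$ be the mass of the intensity on $I=[t,1.1t]$. The points outside $I$ have sum at most $0.4$ with probability $\gg1$, since the intensity is at most $4\,dv/v$. If there are also exactly $k$ points in $I$, then $4\Theta\le W\le5\Theta$. Therefore $\mathfrak m^k/k!\ll w^{-1/2}$, and $\mathfrak m\ll kw^{-1/2k}$. By Cauchy's inequality and $|D|^2\le2\re D$,
\be\label{Dsmall}
\int_t^{1.1t}|D(v)|\,\frac{dv}v\ll t^{-1/2}w^{-\min(t,\,1/10)/20}\qquad(0<t\le T/100).
\ee

\emph{Step 3: the contradiction.} Put
$$
B(s)=\Delta\bigl(e^{-st}\one_{(2,6K]}(t)/t\bigr),\qquad\psi(t)=tf_0(t).
$$
Then $\la B,\psi\ra=\Delta(f_0)$ and $R_2e^B=R_{6K}e^{B(0)}$. We claim that
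\be\label{ejB}
\gamma^*\la e^{jB},\psi\ra\ll w^{-4}\qquad(1\le j\le1000).
\ee

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and put
$$
Q(s)=\frac1{2\pi}\int\hat\chi(i\tau)R_2(s+i\tau)\,d\tau.
$$
The distributions of $R_2$ and $R_2e^B$ agree on $(-\infty,2)$. So the distribution of $R_2e^B-Q$ is $1-\chi$ times that of $R_{6K}e^{B(0)}$. We have $e^{jB}-(Q/R_2)^j=(R_2e^B-Q)\Phi$ with $\Phi$ tame. Pairing with $\psi$ gives
\begin{gather*}
\frac1{2\pi}\int\Phi(i\tau)e^{B(0)}\la R_{6K},\psi_\tau\ra\,d\tau,\quad\text{where}\\
\psi_\tau(t)=(1-\chi(t))\chi_0(t)\int\chi_0(t')\psi(t+t')e^{i\tau t'}\,dt'.
\end{gather*}
Each $\psi_\tau$ is supported in $[1,6K]$, and $\|\psi_\tau\|_\infty$ decays faster than any power of $|\tau|$. By \eqref{adm}, we may replace $e^{jB}$ in \eqref{ejB} by $(Q/R_2)^j$, with an error $O(e^{-N/2})$.

Now $(Q/R_2)^j(s)$ is the integral, against $\prod_{l\le j}\hat\chi(i\tau_l)\,d\tau_l/2\pi$, of $e^{\Delta(y)}$ with
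$$
y(t)=e^{-st}\one_{(0,2]}(t)\sum_{l\le j}e_{i\tau_l}(t).
$$
It is entire and bounded in vertical strips. So we may move the line of integration in the pairing to $\re s=-\beta$, where $\beta=(\log w)/1000$. On that line we use \eqref{key}. The range $t\le1/\beta$ contributes $O(\sum_l\log(2+|\tau_l|))$ to the exponent. For $1/\beta<t\le2$ we have $|y(t)|\le2je^{\beta t}/t$, while the right side of \eqref{Dsmall} is at most $t^{-1/2}e^{-2.5\beta t}$. This range therefore contributes $O(\beta^{1/2})$. It follows that $\gamma^*((Q/R_2)^j)\ll w$ on the line. There we also have $\hat\psi(s)\ll e^{-K\beta/2}|s|^{-2}=w^{-5}|s|^{-2}$, and \eqref{ejB} follows.

By \eqref{key} and \eqref{Dsmall}, $\gamma^*(e^{\zeta B(i\tau)})\ll1$ for real $\tau$ and complex $|\zeta|\le w^{1/200}$. Hence
$$
\gamma^*\la e^{\zeta B},\psi\ra=\sum_{k\ge1}c_k\zeta^k,\qquad c_k\ll w^{-k/200},\qquad c_1=\gamma^*(\Delta(f_0)).
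$$
So \eqref{ejB} gives $\sum_{k\le1000}c_kj^k\ll w^{-4}$ for $1\le j\le1000$. Solving this Vandermonde system, we get $c_1\ll w^{-4}$. This contradicts \eqref{lower}.
\end{proof}

\begin{lemma}\label{large}
If $\gamma$ is $N$-admissible, $|f|\le1$ and $f$ is supported on $[K,4K]$, then $\gamma(\Delta(f))\ll N^{-1/15}$.
\end{lemma}

\begin{proof}
Let $F(\xi)=\gamma(e^{-\xi\Delta(f_0)})$. By \eqref{norms}, $|F|\le1$ on $[0,\infty)$. By Lemma \ref{growth} and Cauchy's estimate, Lemma \ref{markov} applies with $k=\lceil Tw\rceil+1$ and $\delta=2e/w^3$. Thus $\gamma(\Delta(f_0))\ll1/w$ for every $N$-admissible $\gamma$. With $\xi_1=w^{2/3}$, write
$$
\gamma(\Delta(f))=\gamma\bigl(\Delta(f)e^{-\xi_1\Delta(f_0)}\bigr)+\int_0^{\xi_1}\gamma\bigl(\Delta(f)e^{-\xi\Delta(f_0)}\Delta(f_0)\bigr)\,d\xi.
$$
The first term is $O(\xi_1^{-1/2})$ by Lemma \ref{smooth}. The integrand is $O(1/w)$ by the bound just proved and \eqref{shift}. The total is $O(w^{-1/3})$.
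\end{proof}

\section{The descent to smaller primes}\label{sec:small}

Put $A(s)=\Delta(e_s\one_{(0,K]})$, so that $R_K=e^A$, and let $\zeta=(\log N)/(100K)$. For real $s\le0$ we have $e_s\ge0$, so $e^{-A(s)}$ is a probability measure on patterns. At $s=-\zeta$, a typical pattern has very many parts of each size. We show that this measure is nearly invertible, as far as $\gamma$ can tell.

\begin{lemma}\label{invert}
For large $N$ there is $Z\in\BB$ with $\|Z\|\le N$ such that
$$
\gamma(X)=\gamma(XZe^{-A(-\zeta)})+O(N^{-1/100})
$$
whenever $\gamma$ is $N$-admissible, $\|X\|\le1$ and $\|X\|'\le e^{N/4}$.
\end{lemma}

\begin{proof}
For real $\tau$, the difference $R_{4K}(i\tau)-R_K(i\tau)$ is $\Delta(e_{i\tau}\one_{(K,4K]})$ times an element of norm $\|\cdot\|'\ll(1+|\tau|)^{O(1)}$. By Lemma \ref{large}, \eqref{shift} and \eqref{adm}, every $N/2$-admissible $\gamma'$ therefore satisfies
\be\label{gap}
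\gamma'(X'\la R_K,\psi\ra)\ll N^{-1/15}\|X'\|'\|\psi\|_{C^m}\qquad(\operatorname{supp}\psi\subseteq[1,4K])
\ee
for all $X'\in\BB$, with an absolute $m$.

Let $\chi$ be smooth, equal to $1$ on $[-1,2K]$ and supported in $[-2,3K]$. Put
$$
Q(s)=\la R_K,\chi(t)e^{-st}\ra=\frac1{2\pi}\int\hat\chi(i\tau)e^{A(s+i\tau)}\,d\tau,\qquad Z=Q(-\zeta).
$$
The first expression shows that $\|Z\|\ll e^{3K\zeta}\zeta^{O(1)}$, so $\|Z\|\le N$. The second shows, by dominated convergence, that $e^{-A(s)}Q(s)\to1$ as $s\to+\infty$. It also gives
$$
Q'-A'Q=\frac1{2\pi}\int\hat\chi(i\tau)\Delta(y_\tau)e^{A(s+i\tau)}\,d\tau,
$$
where $y_\tau(v)=e^{-sv}(1-e^{-i\tau v})\one_{(0,K]}(v)$.

For $\re s>0$, insert $e^{A(s+i\tau)}=\la R_K,\chi_0(t)e^{-(s+i\tau)t}\ra$. Integration in $\tau$ then produces the factor $\chi(t)-\chi(t+v)$. For $t\ge-1$ and $0\le v\le K$, this vanishes unless $K\le t\le3K$. So we may replace $\chi_0$ by a smooth $\chi_1$ equal to $1$ on $[K,3K]$ and supported in $[1,4K]$. By analytic continuation, for all $s$,
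$$
(e^{-A}Q)'(s)=\frac{e^{-A(s)}}{2\pi}\int\hat\chi(i\tau)\Delta(y_\tau)\la R_K,\chi_1(t)e^{-(s+i\tau)t}\ra\,d\tau.
$$

Apply $\gamma^X$ to this identity. For $-\zeta\le s\le0$ we have $\|e^{-A(s)}\|=1$ and $\|e^{-A(s)}\|'\le e^{N/4}$. Using \eqref{gap} for $\gamma^{Xe^{-A(s)}}$, we get the bound $O(N^{-1/15}e^{5K\zeta}\zeta^m)=O(N^{-1/60}\zeta^m)$. For $s\ge0$, we use \eqref{gap} for $\gamma^X$ and the tameness of $e^{-A}$, and get $O(N^{-1/15}e^{-s}(1+s)^{O(1)})$. Integration over $-\zeta\le s<\infty$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
By linearity we may suppose that $0\le f\le1$. Put
$$
F(\xi)=\gamma(e^{-\xi\Delta(f)}),\qquad M=e^{\zeta/u}=(\log N)^{10^4},\qquad k=\lceil400Ku\rceil.
$$
Then $|F|\le1$ on $[0,\infty)$, and $N^4\le M^k\le N^5$. For $0\le\xi\le M$, apply Lemma \ref{invert} with $X=(\Delta(f)/2)^ke^{-\xi\Delta(f)}$. Since $e_{-\zeta}\ge M/2$ on $[1/u,1]$, Lemma \ref{smooth} gives
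$$
|F^{(k)}(\xi)|\le2N\,k!\,(2/M)^{k/2}+O(2^kN^{-1/100})\le k!\,(3M^{-1/500})^k.
$$
By Lemma \ref{markov}, $\gamma(\Delta(f))=-F'(0)\ll u^2M^{-1/500}\ll u^{-4}$.
\end{proof}

\section{The construction}\label{sec:constr}

As in \cite{Fo}, we perturb the constant sequence by a smooth function of the logarithmic sizes of the prime factors. Our function is a combination of four products, each governed by a convolution equation of the kind studied in \cite{GS}. Notation is now reset.

Let $\varphi$ be smooth on $[0,\infty)$ and zero near $0$. With $\delta_0$ the unit mass at $0$, put
$$
E_\varphi=\delta_0+\sum_{k\ge1}\frac{(-1)^k}{k!}\Bigl(\frac{\varphi(t)}t\Bigr)^{*k}.
$$
Call $\varphi$ \emph{$U$-null} if $E_\varphi$ is supported in $[0,U]$. In that case $e^{-\rho t}\varphi(t)$ is $U$-null and $\varphi(t/\delta)$ is $U\delta$-null. The sum of a $U$-null function and a $U'$-null function is $(U+U')$-null.

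Fix a smooth non-decreasing $f$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and write $E_{-f}=\delta_0+Z$.

\begin{lemma}\label{null}
The function $Z(t)$ has a positive limit as $t\to\infty$. For each large $U$ there is a smooth real $U$-null function $\varphi_U$ with $\varphi_U=f$ on $[0,U/2]$ and $|\varphi_U(t)-f(t)|\le U^{-t/7}$ for all $t$.
\end{lemma}

\begin{proof}
Let $R(t)=E_f([0,t])$. From $tE_f=-f*E_f$ and $tZ=f+f*Z$ we find, for $t>2$,
\begin{gather*}
tR(t)=\int_0^2(1-f(v))R(t-v)\,dv,\qquad tR'(t)=-\int_1^2f'(v)R(t-v)\,dv,\\
tZ'(t)=-\int_1^2f'(v)\bigl(Z(t)-Z(t-v)\bigr)\,dv.
\end{gather*}
So each of $|R(t)|$ and $|Z'(t)|$ is at most $2/t$ times its maximum on $[t-2,t]$. It follows that $R,R',Z'\ll t^{-t/3}$. In particular $Z$ has a limit. This limit is positive, because the Laplace transform of $E_{-f}$ is $\asymp1/s$ as $s\to0^+$.

Fix a smooth $\chi$ which is $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$. Put $R_1(t)=\chi(t/U)R(t)$ and $W=R_1'+R_1*Z'=R_1'*E_{-f}$. Then $W$ vanishes on $[0,U/2]$ and $W(t)\ll t^{-t/4}$, so $|W(t)|\le U^{-t/5}$. Define
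$$
\varphi_U(t)=f(t)+t\sum_{j\ge1}\frac{W^{*j}(t)}j.
$$
Since $\int|W(t)|U^{t/6}\,dt\le1/2$, the sum over $j$ is at most $2U^{-t/6}$ in modulus. This gives the stated bound. Finally, $E_{\varphi_U}=E_f*(\delta_0-W)=E_f-R_1'$, which vanishes beyond $U$.
\end{proof}

Fix $K\ge32$ so large that $\varphi_K$ exists and $|\varphi_K-f|\le1/100$. With $\ell=\log(1/\eta)$, put
$$
\eta'=\frac\eta4,\qquad U=\frac{100K\ell}{\log\ell},\qquad\delta=\frac{\eta'}U,\qquad\rho=\frac{3K\ell}{\eta'}.
$$
Thus $\delta\asymp\vartheta(\eta)$. For small $\eta$ we have $(\log U)/(7\delta)\ge2\rho$ and $\rho\delta\ge2$. The three functions
$$
\phi(t)=\varphi_U(t/\delta),\qquad\phi_*(t)=\varphi_U(8t/\delta),\qquad\psi(t)=e^{-\rho t}\varphi_K(Kt/\eta')
$$
are non-negative and $\eta'$-null. For a multiset $\pi=\{t_1,\dots,t_k\}$ of positive numbers, write $\varphi[\pi]=\prod\varphi(t_i)$. For $\pi$ with sum $1$ and $0\le c\le1/2$, define
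\be\label{G}
G(\pi)=(2+c)\phi[\pi]-(\phi+\psi)[\pi]-e^{-\rho}(2\phi)[\pi]-c\,\phi_*[\pi].
\ee
Each of the four products comes from an $\eta/2$-null function. The second and third terms make $G$ largest at $\pi=\{1\}$, and the last removes the parity bias. For symmetric functions $F$, put
$$
I(F)=\sum_{k\ge1}\frac1{k!}\int_{t_1+\dots+t_k=1}\frac{F(\{t_1,\dots,t_k\})}{t_1\cdots t_k}\,dt_1\cdots dt_{k-1}.
$$

\begin{lemma}\label{lem:G}
For small $\eta$ we have $|G(\pi)|\le G(\{1\})$ for all $\pi$, and $c$ can be chosen so that $I(G)=0$.
\end{lemma}

\begin{proof}
We may assume that $k\le8/\delta\le\eta^{-2}$, since otherwise $G(\pi)=0$. Put
$$
P=\prod_i f(t_i/\delta),\qquad P_*=\prod_if(8t_i/\delta),\qquad\Sigma=\sum_{t_i\ge\eta'/16}e^{-\rho t_i}\le\eta.
$$
By Lemma \ref{null}, $\phi(t)$ and $\phi_*(t)$ equal $f(t/\delta)$ and $f(8t/\delta)$ for $t<\eta'/16$. For larger $t$ they differ from $1$ by at most $e^{-2\rho t}\le\eta^3e^{-\rho t}$. Hence
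\be\label{approx}
\phi[\pi]=P(1+O(\eta^3\Sigma)),\qquad\phi_*[\pi]=P_*(1+O(\eta^3\Sigma)).
\ee
The function $\psi$ vanishes for $t\le\eta'/K$, so $\psi\ll\eta^3$, and $\phi=1+O(\eta^3)$ on its support. If $P=0$, the first three terms of \eqref{G} vanish and $|G(\pi)|\le c+O(\eta)$.

If $P>0$, then $P_*=1$ and $k\le1/\delta$, so $2^ke^{-\rho}\le\eta$. Moreover,
\be\label{G2}
G(\pi)=\phi[\pi]\bigl(1+c-\Sigma'-2^ke^{-\rho}\bigr)-c\,\phi_*[\pi],
\ee
where $\Sigma'=\prod(1+\psi(t_i)/\phi(t_i))-1$ satisfies $0.9\Sigma\le\Sigma'\ll\eta$. For $k=1$ we have $\Sigma=e^{-\rho}$ and $\Sigma'\le1.1e^{-\rho}$, so $G(\{1\})\ge1-3.2e^{-\rho}$. For $k\ge2$,
$$
-c-O(\eta)\le G(\pi)\le1-4e^{-\rho}-0.9\Sigma+O(\eta^3\Sigma)\le1-4e^{-\rho}.
$$
This proves the first assertion.

We have $I(P)=Z(1/\delta)/\delta$ and $I(P_*)=8Z(8/\delta)/\delta$, so $I(P_*)/I(P)\to8$ as $\eta\to0$. By \eqref{approx} and \eqref{G2}, $I(G)/I(P)\to1-7c$. So $I(G)$ changes sign between $c=0$ and $c=1/2$.
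\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $c$ as in Lemma \ref{lem:G}. Let $\pi_n$ be the multiset of the numbers $\log p/\log n$ with $p|n$. Put $a_1=1$ and
$$
a_n=1+b_n,\qquad b_n=\mu(n)\frac{G(\pi_n)}{G(\{1\})}\qquad(n>1).
$$
Then $0\le a_n\le2$, and $a_p=0$ for every prime $p$.

From here on, constants may depend on $\eta$. Let $F$ be a smooth symmetric function which vanishes when some part is at most $\delta/8$. Let $h=ye^{-c_1\sqrt{\log y}}$ with $c_1>0$ small, and let $d\le y^{1-\eta/2}$ be squarefree. The Prime Number Theorem, in the form of \cite[Lemma 2.2]{Fo}, gives
\begin{multline}\label{PNT}
\sum_{\substack{y<n\le y+h\\ d|n}}\mu^2(n)F(\pi_n)
=\frac h{d\log y}\sum_{k\ge1}\frac1{k!}\int\frac{F(\pi'\cup\{t_1,\dots,t_k\})}{t_1\cdots t_k}\\
+O\Bigl(\frac hde^{-c_1\sqrt{\log y}}\Bigr).
\end{multline}
Here $\pi'$ consists of the numbers $\log p/\log y$ with $p|d$, and the integral is over $t_1+\dots+t_k=1-\log d/\log y$.

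Take $F(\pi)=(-\varphi)[\pi]$, with $\varphi$ one of the four functions in \eqref{G}. The main term in \eqref{PNT} is then a multiple of the density of $E_\varphi$ at $1-\log d/\log y$. This vanishes when $d\le x^{1-\eta}$ and $y\ge x^{1-\eta/4}$. We sum over consecutive intervals, and estimate trivially both the last one and the range $n\le x^{1-\eta/4}$. The result is
$$
\sum_{\substack{n\le x\\ d|n}}b_n\ll\frac xde^{-\frac12c_1\sqrt{\log x}}\qquad(d\le x^{1-\eta}),
$$
which gives $R(1-\eta)$ with $g(d)=1/d$.

It remains to verify $M(\delta/16)$ for $(b_n)$. The term $d=1$ is acceptable by \eqref{PNT} with $F=G$, because $I(G)=0$. If $b_n\ne0$, every prime factor of $n$ exceeds $n^{\delta/8}$. So for $1<d\le x^{\delta/16}$ only the integers $n\le x^{1/2}$ contribute, and their total is $O(x^{1/2}\log x)$. Since $\delta\asymp\vartheta(\eta)$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

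\bibitem{Bo} E. Bombieri, \emph{The asymptotic sieve}, Rend. Accad. Naz. XL (5) \textbf{1/2} (1975/76), 243--269.

\bibitem{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{Fo} K. Ford, \emph{On Bombieri's asymptotic sieve}, Trans. Amer. Math. Soc. \textbf{357} (2005), 1663--1674; arXiv:math/0401215.

\bibitem{FM} K. Ford and J. Maynard, \emph{On the theory of prime producing sieves}, arXiv:2407.14368.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Asymptotic sieve for primes}, Ann. of Math. (2) \textbf{148} (1998), 1041--1065.

\bibitem{GS} A. Granville and K. Soundararajan, \emph{The spectrum of multiplicative functions}, Ann. of Math. (2) \textbf{153} (2001), 407--470.

\bibitem{Ko} D. Koukoulopoulos, \emph{The distribution of prime numbers}, Grad. Stud. Math. \textbf{203}, Amer. Math. Soc., 2019.

\bibitem{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.

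\bibitem{LWW} G. L\"u, Z. Wang and J. Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242.

\bibitem{MV} M. R. Murty and A. Vatwani, \emph{Twin primes and the parity problem}, J. Number Theory \textbf{180} (2017), 643--659.

\bibitem{NS} N. Nisan and M. Szegedy, \emph{On the degree of Boolean functions as real polynomials}, Comput. Complexity \textbf{4} (1994), 301--313.

\bibitem{OA} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, September 2026, github.com/openai/math.

\bibitem{Se} A. Selberg, \emph{On elementary methods in primenumber-theory and their limitations}, Den 11te Skandinaviske Matematikerkongress (Trondheim, 1949), Oslo, 1952, 13--22.

\end{thebibliography}

\end{document}
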